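\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\let\phi=\varphi
\newcommand{\eps}{\varepsilon}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\size}[1]{\lVert #1\rVert}
\newcommand{\aw}{\mathrm{aw}}
\newcommand{\haw}{\mathrm{haw}}
\newcommand{\saw}{\mathrm{saw}}
\newcommand{\CQ}{\mathrm{\#CQ}}
\newcommand{\ECQ}{\mathrm{\#ECQ}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\Old}{\mathrm{Old}}
\newcommand{\New}{\mathrm{New}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Wone}{\mathrm{W}[1]}

\title{Counting Answers to Conjunctive Queries of Bounded Adaptive Width in Polynomial Time}
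\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the classes of hypergraphs, of arbitrary arity, for which the answers to a conjunctive query in a database can be counted efficiently.
\begin{itemize}
\item If the adaptive width is bounded, then the number of answers has a fully polynomial randomised approximation scheme (FPRAS). If, in addition, no variable is quantified, then this number can be computed exactly in deterministic polynomial time.
\item If disequalities and negations are allowed, then there is a fixed-parameter tractable approximation scheme (FPTRAS) whenever the adaptive width stays bounded under deletion of hyperedges.
\end{itemize}
For recursively enumerable classes both width conditions are necessary, unless $\Wone$ has randomised fixed-parameter algorithms. This settles the two questions left open by Focke, Goldberg, Roth and \v{Z}ivn\'y, whose FPRAS requires bounded fractional hypertreewidth.

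In particular, conjunctive queries of bounded submodular width can be decided in polynomial time, which answers a question of Marx (JACM 2013). The best previous algorithms took fixed-parameter or quasipolynomial time, and exact counting was not known to be fixed-parameter tractable.
\end{abstract}

\section{Introduction}

The difficulty of evaluating a conjunctive query depends on the hypergraph formed by its atoms. When the arity is unbounded, two width measures of this hypergraph have marked the limits of what is known. Bounded \emph{fractional hypertreewidth} gives a polynomial-time algorithm~\cite{GM,Marx10}. Bounded \emph{adaptive width}, or equivalently bounded submodular width, is a strictly weaker condition~\cite{Marx11} and characterises fixed-parameter tractability~\cite{Marx13}. Marx~\cite{Marx13} asked about polynomial-time solvability of the classes in between.

Focke, Goldberg, Roth and \v{Z}ivn\'y~\cite{FGRZ} met the same gap in approximate counting. They gave an FPRAS for bounded fractional hypertreewidth and an FPTRAS for bounded adaptive width. For queries with negations they gave an FPTRAS for bounded treewidth and arity. They asked whether bounded adaptive width suffices for an FPRAS, and whether it suffices for an FPTRAS when negations are present.

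We close the gap for decision, exact counting and approximate counting, and we find the tractability criterion for queries with negations. The problems are defined in Section~\ref{sec:background} and the results are stated in Section~\ref{sec:results}.

\subsection{Technical Background}\label{sec:background}

We use the setting of~\cite{FGRZ}. A \emph{database} $\calD$ has a finite universe $U$ and finitely many relations, each given as a list of tuples. A \emph{conjunctive query} (CQ) $\phi$ is a conjunction of predicates $R(y_1,\dots,y_j)$ in which some variables are existentially quantified and the others are \emph{free}. An \emph{extended} conjunctive query (ECQ) may also contain negated predicates $\neg R(y_1,\dots,y_j)$ and disequalities $y\neq y'$. A \emph{solution} is a map from all variables to $U$ that satisfies every atom. An \emph{answer} is the restriction of a solution to the free variables. The size $\size{\phi}$ is the number of variables plus the total arity of the atoms. The size $\size{\calD}$ is the number of relations and elements plus the total length of the tuples.

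The hypergraph $H(\phi)$ has the variables as vertices, and the variable sets of the predicates and negated predicates as hyperedges. Disequalities contribute no hyperedges. For a class $\calC$ of hypergraphs, which we assume to have no isolated vertices, $\Phi_\calC$ is the class of ECQs with $H(\phi)\in\calC$. For a class $\Phi$ of ECQs we consider the following problem.
\begin{description}\setlength{\itemsep}{0pt}\setlength{\parskip}{0pt}
\item[Name:] $\ECQ(\Phi)$
\item[Input:] A query $\phi\in\Phi$ and a database $\calD$ interpreting its relation symbols.
\item[Parameter:] $\size{\phi}$.
\item[Output:] The number of answers.
\end{description}
Its restriction to CQs is $\CQ(\Phi)$. An approximation scheme receives $\eps,\delta\in(0,1)$ and must have relative error at most $\eps$ with probability at least $1-\delta$. It is an \emph{FPRAS} if its running time is polynomial in $\size{\phi}+\size{\calD}$, $1/\eps$ and $\log(1/\delta)$. An \emph{FPTRAS} may take an extra factor $f(\size{\phi})$, for a computable~$f$.

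\begin{defn}[tree decomposition, adaptive width~\cite{Marx11}]
A \emph{tree decomposition} of a hypergraph $H=(V,E)$ is a tree whose nodes carry subsets of $V$, called bags, such that each hyperedge lies in a bag and the bags containing any given vertex form a subtree. A \emph{fractional independent set} is a map $\mu\colon V\to[0,1]$ with $\sum_{v\in e}\mu(v)\le1$ for all $e\in E$. The \emph{adaptive width} $\aw(H)$ is the least $k$ such that, for each such $\mu$, some tree decomposition has only bags of $\mu$-weight at most~$k$.
\end{defn}

\subsection{Our Results}\label{sec:results}

\paragraph{Bounded Adaptive Width}
Our first theorem replaces fractional hypertreewidth by adaptive width in~\cite[Theorem~16]{FGRZ}.

\begin{thm}\label{thm:fpras}
Let $k\ge2$ be an integer and let $\calC$ be a class of hypergraphs of adaptive width at most~$k$. Then $\CQ(\Phi_\calC)$ has an FPRAS, with running time $(\size{\phi}+\size{\calD})^{O(k\log k)}\cdot\poly(1/\eps,\log(1/\delta))$.
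\end{thm}

Approximation is needed here, since counting answers exactly is $\#\mathrm{P}$-hard even for acyclic queries~\cite{PS}. Solutions, on the other hand, can be counted exactly.

\begin{thm}\label{thm:exact}
There is a deterministic algorithm that, given an integer $k\ge2$, a CQ $\phi$ with $\aw(H(\phi))\le k$ and a database $\calD$, computes the number of solutions in time $(\size{\phi}+\size{\calD})^{O(k\log k)}$.
\end{thm}

Solutions are homomorphisms between relational structures. Thus homomorphisms can be detected and counted in polynomial time on every class of bounded adaptive, or submodular, width.

\paragraph{Matching Lower Bound}
We say that \emph{$\Wone$ is intractable} if the parameterised clique problem has no bounded-error randomised fixed-parameter algorithm. This assumption is implied by the randomised Exponential Time Hypothesis used in~\cite{FGRZ}. Each of conditions (2)--(6) below gives a randomised fixed-parameter algorithm for deciding whether an answer exists. So our algorithms and a known hardness result (Theorem~\ref{thm:hard}) give a full classification.

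\begin{cor}\label{cor:dichotomy}
Assume that $\Wone$ is intractable. For every recursively enumerable class $\calC$ of hypergraphs, the following are equivalent.
\begin{enumerate}[(1)]\setlength{\itemsep}{0pt}
\item $\calC$ has bounded adaptive width.
\item $\CQ(\Phi_\calC)$ has an FPRAS.
\item $\CQ(\Phi_\calC)$ has an FPTRAS.
\item Solutions of CQs in $\Phi_\calC$ can be counted exactly in polynomial time.
\item Whether a CQ in $\Phi_\calC$ has an answer can be decided in polynomial time.
\item Whether a CQ in $\Phi_\calC$ has an answer can be decided in fixed-parameter time.
\end{enumerate}
\end{cor}

\paragraph{Disequalities and Negations}
A negated predicate whose relation is empty imposes no constraint. Negations can therefore switch hyperedges off, and the width measure has to allow for this.

\begin{defn}[$\haw$, $\saw$]
The \emph{hereditary adaptive width} $\haw(H)$ is the maximum adaptive width of a hypergraph $(\bigcup F,F)$ with $F\subseteq E(H)$. The \emph{signed adaptive width} $\saw(\phi)$ of an ECQ is the same maximum for $H(\phi)$, taken only over sets $F$ that contain the hyperedges of all non-negated predicates. Thus $\saw(\phi)\le\haw(H(\phi))$.
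\end{defn}

\begin{thm}\label{thm:ecq}
If $\Phi$ has bounded signed adaptive width, then $\ECQ(\Phi)$ has an FPTRAS. If $\Wone$ is intractable and $\calC$ is recursively enumerable, then $\ECQ(\Phi_\calC)$ has an FPTRAS if and only if $\calC$ has bounded hereditary adaptive width.
\end{thm}

The first statement covers the query classes of both FPTRASes in~\cite[Theorems~5 and~13]{FGRZ}. An FPRAS is impossible even at treewidth~$1$, unless $\mathrm{NP}=\mathrm{RP}$~\cite[Observation~10]{FGRZ}.

The second statement shows that bounded adaptive width does \emph{not} suffice for an FPTRAS for ECQs. Indeed, add to the complete graph $K_n$ a hyperedge containing all vertices. The result has adaptive width~$1$, but its hereditary adaptive width is at least $n/2$.

\subsection{Related Work}

The FPRAS of~\cite{FGRZ} extends the one of Arenas, Croquevielle, Jayaram and Riveros~\cite{ACJR} for bounded hypertreewidth. The work closest to Theorem~\ref{thm:exact} is by Lanzinger~\cite{Lan26}. Building on Korchemna, Lokshtanov, Saurabh, Surianarayanan and Xue~\cite{KLSSX}, he shows that bounded adaptive width implies logarithmic fractional hypertreewidth, and hence quasipolynomial time. He obtains polynomial time when the incidence degeneracy or the primal independence number is also bounded, because the fractional hypertreewidth is then bounded. Whether exact counting is fixed-parameter tractable for all classes of bounded adaptive width is left open there and in~\cite{KR}.

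For queries with negations, efficient evaluation is known under $\beta$-acyclicity~\cite{BB}, bounded nest-set width~\cite{Lan21} and bounded fractional signed hyperorder width~\cite{CI,FK}. Maximising a width measure over sets of hyperedges goes back to Gottlob and Pichler~\cite{GP}.

\subsection{Algorithmic Methods and Proof Techniques}

When only the adaptive width is bounded, different solutions may need different separators. Branching over the separators at each of logarithmically many levels gives quasipolynomial time. Our task is to make these branches share polynomially many subproblems.

In Section~\ref{sec:sweeps} we build a binary tree of logarithmic depth. Each node carries a \emph{sweep}, which is a family of parallel separators indexed by a threshold. Sweeps are obtained from the linear program of~\cite{KLSSX}, from the minimax bound on its value in~\cite{Lan26}, and from ball growing in the manner of~\cite{KLSSX}. We include these arguments because we need the whole family of separators.

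In Section~\ref{sec:few} we give each separator a \emph{charge}, distributed over the hyperedges. One part pays for describing the values of a solution on the separator. It adapts Marx's ordering of a fractional separator by scale~\cite{Marx13}, and we discard partial assignments of small probability much as in~\cite{ANS}. The other part pays for describing the separator itself. A quadratic potential then lets us choose thresholds so that the charges of different levels do not accumulate in one place. As a result, every subproblem has a description of logarithmic length. The second part of the charge and the potential are the main new ingredients.

In Section~\ref{sec:cq} we assemble the subproblems into a circuit, to which the FPRAS of Meel and de~Colnet~\cite{MdC} applies. A solution may be represented many times in this circuit. To count exactly, we apply inclusion--exclusion to the parallel separators of a sweep. In Section~\ref{sec:ecq}, exact counting lets us remove negations by the usual inclusion--exclusion formula, after which we follow the reduction of~\cite{FGRZ} from approximate counting to decision.

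\section{Technical Preliminaries}

\subsection{Approximation Schemes and Hardness}

A \emph{DNNF} is a Boolean circuit built from literals and constants by $\wedge$- and $\vee$-gates, in which the subcircuits feeding any $\wedge$-gate have pairwise disjoint sets of variables. Substituting constants for variables preserves this property, and a satisfying assignment, if one exists, can be found in polynomial time~\cite{Dar}. We use the following three results.

\begin{thm}[\cite{MdC}]\label{thm:dnnf}
There is an FPRAS for counting the satisfying assignments of a DNNF.
\end{thm}

\begin{thm}[\cite{DLM}]\label{thm:dlm}
Let $G$ be an $r$-uniform hypergraph. Suppose that we are given $V(G)$, $r$, and an oracle that decides, for disjoint $W_1,\dots,W_r\subseteq V(G)$, whether some hyperedge has a vertex in each $W_i$. Then $|E(G)|$ can be approximated with relative error $\eps$ and failure probability $\delta$ in time $f(r)\cdot\poly(|V(G)|,1/\eps,\log(1/\delta))$, for a computable~$f$.
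\end{thm}

\begin{thm}[{\cite[Theorem~1.4]{Lan26}}]\label{thm:hard}
If $\calC$ is recursively enumerable and has unbounded adaptive width, then deciding whether a CQ in $\Phi_\calC$ has an answer in a given database is $\Wone$-hard.
\end{thm}

The last result is stated in~\cite{Lan26} for submodular width, which is at least the adaptive width. The parameter there is the size of the hypergraph. This makes no difference, as atoms with the same variable set can be merged. The earlier lower bound of Marx~\cite{Marx13} assumes the Exponential Time Hypothesis.

\subsection{From Queries to Constraints}

Until the end of Section~\ref{sec:cq}, fix a CQ $\phi$, a database $\calD$ and an integer $k\ge2$ such that $H=H(\phi)=(V,E)$ has $\aw(H)\le k$. For $e\in E$, let $R_e$ be the set of maps $e\to U$ satisfying all atoms with variable set~$e$. Then $\sigma\colon V\to U$ is a solution exactly when $\sigma|_e\in R_e$ for all~$e$. Let $N$ be the least power of two with $N\ge\max\{4,\size{\phi}+\size{\calD}\}$. It bounds $|V|$, $|E|$, $|U|$ and every $|R_e|$, and we may assume $k\le N$. We write $\log$ for the binary logarithm. All constants in $O(\cdot)$ are absolute.

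Two distinct vertices are \emph{adjacent} if they share a hyperedge. Paths, connected sets and components refer to this graph, and a path may consist of one vertex. For $X\subseteq V$, let $\partial X$ be the set of vertices outside $X$ with a neighbour in $X$, and let $E_X$ be the set of hyperedges meeting~$X$. For $g\colon E\to\mathbb{R}_{\ge0}$, write $g(F)=\sum_{e\in F}g(e)$ and $g[v]=\sum_{e\ni v}g(e)$. A hyperedge contains at most two vertices of an induced path $P$, so
\begin{equation}\label{eq:path}
\sum_{v\in P}g[v]\le 2g(E_P).
\end{equation}

\begin{defn}[subproblem, extension]
A \emph{subproblem} is a pair $(C,\alpha)$, where $C\subseteq V$ is non-empty and connected and $\alpha\colon\partial C\to U$. An \emph{extension} is a map $\gamma\colon C\to U$ such that $\alpha\cup\gamma$ satisfies $R_e$ for every $e\in E_C$. The number of extensions is $\ext(C,\alpha)$.
\end{defn}

\begin{obs}\label{obs:list}
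Suppose that some vertices are assigned values one after another. At each step, every value has a non-negative rational weight, computable in polynomial time from the earlier values, and these weights sum to at most~$1$. Then at most $2^L$ assignments have a product of weights of at least $2^{-L}$, and they can be listed in time $2^L\poly(N,L)$.
\end{obs}
\begin{proof}
After each step the products sum to at most $1$, and products never increase. So it suffices to keep the at most $2^L$ partial assignments whose product is at least $2^{-L}$.
\end{proof}

\section{Using Fractional Separators to Decompose the Query}\label{sec:sweeps}

\subsection{Sweeps}

The set of \emph{thresholds} is $T=\{(2i-1)/(2N)\mid 1\le i\le N\}$. We write $\Ex_t$ for the average over $t\in T$. A \emph{scale} is one of the numbers $1,1/2,1/4,\dots,1/N$.

\begin{defn}[sweep, $\xi(v)$, $J(v)$]
A \emph{sweep} is a pair of maps $s\colon E\to\{1/N,2/N,\dots\}$ and $p\colon E\to\{0,1/N,\dots,1\}$ with $|p(e)-p(f)|\le s[v]$ whenever $v\in e\cap f$. The scale $\xi(v)$ of a vertex is the largest scale that is at most $s[v]$. We let $J(v)$ be the smallest closed interval with endpoints in $\xi(v)\mathbb{Z}$ that contains $p(e)\pm3\xi(v)$ for all $e\ni v$.
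\end{defn}

If $v\in e\cap f$ then $|p(e)-p(f)|\le\min\{1,s[v]\}<2\xi(v)$. Hence, for all $v\in e$,
\begin{equation}\label{eq:J}
[p(e)-3\xi(v),\,p(e)+3\xi(v)]\subseteq J(v)\subseteq[p(e)-6\xi(v),\,p(e)+6\xi(v)].
\end{equation}

\begin{defn}[cut, $E^i(t)$, $\bar E^i$]
The \emph{cut} at $t\in T$ is $S(t)=\{v\mid t\in J(v)\}$. Its sides $V^0(t)$ and $V^1(t)$ consist of the vertices whose intervals lie below and above $t$, respectively. Let $E^i(t)$ be the set of hyperedges meeting $V^i(t)$, and let $\bar E^i=\bigcup_{t\in T}E^i(t)$.
\end{defn}

\begin{obs}\label{obs:sweep}
Let $t\in T$.
\begin{enumerate}[(a)]\setlength{\itemsep}{0pt}
\item We have $p(e)<t$ on $E^0(t)$ and $p(e)>t$ on $E^1(t)$. So these two sets are disjoint.
\item If $v\in S(t)$, then every neighbour of $v$ of larger scale is in $S(t)$.
\item For a scale $\theta$, the set $\{v\in S(t)\mid\xi(v)\ge\theta\}$ depends on $t$ only through $\lfloor t/\theta\rfloor$.
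\end{enumerate}
\end{obs}
\begin{proof}
Part~(a) holds because $p(e)\in J(v)$ for $v\in e$. If $u$ is a neighbour of larger scale, then $6\xi(v)\le3\xi(u)$, so $J(v)\subseteq J(u)$ by~\eqref{eq:J}. This gives~(b). For~(c), the relevant intervals have endpoints in $\theta\mathbb{Z}$, and $t\notin\theta\mathbb{Z}$.
\end{proof}

Put $\kappa=\lceil\log(128k)\rceil+1$ and $K=8\kappa k+1=O(k\log k)$. The next lemma is the only step of the construction that uses the bound on adaptive width.

\begin{lem}\label{lem:balanced}
Given $w\colon E\to\mathbb{Q}_{\ge0}$, we can compute in polynomial time a sweep with $s(E)\le K$ and $w(\bar E^i)\le0.9\,w(E)$ for $i=0,1$.
\end{lem}
\begin{proof}
We may assume $w(E)=1$. For $x\colon E\to\mathbb{R}_{\ge0}$, give a path $P$ the length $\sum_{v\in P}x[v]$. Let $d_x(e,f)$ be the least length of a path from a vertex of $e$ to a vertex of $f$, or $\infty$ if there is none. This function is symmetric and satisfies the triangle inequality, although $d_x(e,e)$ may be positive.

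\paragraph*{A fractional separator}
We first find $x$ with
\begin{equation}\label{eq:LP}
x(E)\le k\qquad\text{and}\qquad\sum_{f\in E}w(f)\min\{1,d_x(e,f)\}\ge\tfrac12\quad\text{for all }e\in E.
\end{equation}
Call $S\subseteq V$ balanced if $w(E_C)\le1/2$ for every component $C$ of $V\setminus S$. Every tree decomposition has a balanced bag: place the weight of each hyperedge on a bag containing it, and take a weighted centroid of the tree. So for each fractional independent set $\mu$ there is a balanced set of $\mu$-weight at most~$k$. By the minimax theorem, there is a random balanced set $S$ with $\sum_v\mu(v)\Pr(v\in S)\le k$ for all~$\mu$. By linear programming duality, there is an $x\ge0$ with $x(E)\le k$ and $x[v]\ge\Pr(v\in S)$ for all~$v$.

If no component of $V\setminus S$ meets both $e$ and $f$, then $S$ meets every path between them. This event therefore has probability at most $\min\{1,d_x(e,f)\}$. Since $e$ meets at most one component and $S$ is balanced, \eqref{eq:LP} follows. With the usual variables for shortest-path distances, \eqref{eq:LP} is a linear program of polynomial size. We solve it and write $d=d_x$.

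Let $D(e,r)=\{f\mid d(e,f)\le r\}$. By~\eqref{eq:LP}, $w(D(e,1/4))\le2/3$ for every~$e$.

\paragraph*{Two distant sets}
Put $\eta=1/64$ and $\zeta=1/(8\kappa)\le\eta$. We construct $A,B\subseteq E$, not necessarily disjoint, each of weight at least $1/10$, with $d(e,f)\ge\zeta$ for all $e\in A$ and $f\in B$.

Call $v$ small if $x[v]<\eta$. For each component $C$ of the set of small vertices, call $E_C$ a class. The classes are disjoint, and $d(e,f)\ge\eta$ unless $e$ and $f$ lie in a common class.

Suppose first that every class has weight at most $3/4$. If the hyperedges in no class have weight at least $1/4$, we take them as both $A$ and~$B$. Otherwise a union $A$ of classes with weight in $[1/4,3/4]$ can be found greedily, heaviest class first, and we take $B=E\setminus A$.

Now suppose that a class $G=E_C$ has weight more than $3/4$. Choose a maximal set $M\subseteq G$ whose distinct members have distance more than $4\eta$. The balls $D(g,4\eta)$ with $g\in M$ cover~$G$. We claim that $|M|\le128k$. If $|M|\ge2$, take for each $g\in M$ an induced path inside $C$ from $g$ to another member of~$M$. It has an initial segment $P_g$ with length in $[\eta,2\eta)$. No hyperedge meets two of these segments, by the choice of~$M$. Also $x(E_{P_g})\ge\eta/2$ by~\eqref{eq:path}. Hence $|M|\le2k/\eta=128k$.

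Start with $A=\emptyset$ and $B=E$, and repeat the following while $w(A)<1/10$. Choose $g\in M$ so that the sets $G_j=G\cap B\cap D(g,4\eta+j\zeta)$ satisfy $w(G_0)\ge w(G\cap B)/(128k)$. As $2^\kappa>128k$, there is a $j<\kappa$ with $w(G_{j+1})\le2w(G_j)$. Add $G_j$ to $A$ and delete $G_{j+1}$ from~$B$.

Before each round, less than $1/5$ of the weight has been deleted. So $w(G\cap B)>0$ and the round makes progress. All radii are below $1/4$, so the last round deletes weight at most $2/3$. At the end, $w(B)\ge1-1/5-2/3>1/10$. The triangle inequality separates $A$ from $B\cap G$ by at least $\zeta$, and $B\setminus G$ has distance at least $\eta$ from~$A$.

\paragraph*{The sweep}
Let $s(e)$ be the least positive multiple of $1/N$ that is at least $x(e)/\zeta$. Then $s(E)\le K$, and $d_s(e,f)\ge1$ for $e\in A$ and $f\in B$. Put $p(e)=0$ for $e\in A$, and $p(e)=\min\{1,\min_{g\in A}d_s(g,e)\}$ otherwise. If $v\in e\cap f$, then a path reaching $e$ can be continued to $f$ through $v$, and $v$ alone is a path from $e$ to $f$. So $p(f)\le p(e)+s[v]$, and $(s,p)$ is a sweep.

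By Observation~\ref{obs:sweep}(a), $\bar E^1$ avoids $A$. Likewise $\bar E^0$ avoids $B\setminus A$, where $p=1$. If $f\in A\cap B$ then $d_s(f,f)\ge1$, so all vertices of $f$ have scale~$1$ and lie in every cut. Thus $\bar E^0$ avoids all of~$B$.
\end{proof}

\subsection{A Tree of Sweeps}

Let $\lambda=1.01$, and let $h=O(\log N)$ be the least integer with $\lambda^{3h}>15N$. A \emph{node} is a binary string of length at most~$h$. It is a \emph{leaf} if its length is $h$, and \emph{internal} otherwise. There are $N^{O(1)}$ nodes. We write $a\prec b$ if $a$ is a proper prefix of $b$, and in that case $i(a,b)$ is the bit of $b$ that follows~$a$.

We will give each internal node $a$ a sweep, whose associated objects carry the subscript~$a$. For $a\prec b$ define
\[
\bar F(a,b)=\bigcap_{a\prec c\prec b}\bar E_c^{\,i(c,b)}\qquad\text{and}\qquad\bar F(b)=\bigcap_{c\prec b}\bar E_c^{\,i(c,b)},
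\]
where an empty intersection is~$E$.

\begin{lem}\label{lem:tree}
In polynomial time we can choose the sweeps so that $\bar F(b)=\emptyset$ for every leaf $b$, and $s_a(\bar F(a,b))\le15K\lambda^{-3(|b|-|a|)}$ for all $a\prec b$.
\end{lem}
\begin{proof}
Work downwards from the root. At an internal node $b$, apply Lemma~\ref{lem:balanced} to
\[
w_b(e)=\frac{\lambda^{3|b|}}{N}\,\mathbf{1}[e\in\bar F(b)]+\sum_{a\prec b}\lambda^{3(|b|-|a|)}\,\frac{s_a(e)}{K}\,\mathbf{1}[e\in\bar F(a,b)].
\]
These numbers have polynomially many bits. We claim that $w_b(E)\le15$ for every node, including the leaves. This holds at the root, and for a child $bi$ of $b$ we have
\[
w_{bi}(E)=\lambda^3\bigl(w_b(\bar E_b^{\,i})+s_b(E)/K\bigr)\le\lambda^3(0.9\cdot15+1)\le15.
\]
Both assertions follow by looking at the individual summands of $w_b$.
\end{proof}

These sweeps are fixed from now on.

\section{Bounding the Number of Subproblems}\label{sec:few}

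The aim of this section is Lemma~\ref{lem:few}, which lists $N^{O(K)}$ subproblems, among them all those that our algorithms need.

\subsection{Charges}

Consider one sweep. Fix an order of the vertices in which the scales are non-increasing. If an assignment $\sigma$ is defined on $X\subseteq e$, let $n_e(X)$ be the number of members of $R_e$ that agree with $\sigma$ on~$X$. For $v\in e\cap S(t)$, let $B_{e,v}$ be the set of vertices of $e\cap S(t)$ that precede~$v$. For $v\in S(t)$ put
\[
q_t(v;\sigma)=\sum_{e\ni v}\frac{s(e)}{s[v]}\cdot\frac{n_e(B_{e,v}\cup\{v\})}{n_e(B_{e,v})},
\]
with $0/0=0$. This depends only on the values of $\sigma$ at $v$ and at the neighbours of $v$ in $S(t)$ that precede it. Its sum over the possible values of $v$ is at most $1$. So it can serve as a weight in Observation~\ref{obs:list}.

\begin{defn}[charge]
For a scale $\theta$, let $e_{>\theta}$ and $e_{\ge\theta}$ be the sets of vertices of $e$ with scale greater than $\theta$ and at least $\theta$, respectively. For a solution $\sigma$ and $t\in T$, the \emph{charge} of $e$ is
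\[
\omega_t^\sigma(e)=s(e)\left(\frac1{|t-p(e)|}+\sum_{\theta}\frac1\theta\left\lceil\log\frac{n_e(e_{>\theta}\cap S(t))}{n_e(e_{\ge\theta}\cap S(t))}\right\rceil\right).
\]
It depends on $\sigma$ only through $\sigma|_{S(t)}$.
\end{defn}

In the next lemma, part~(b) says that the charge pays for the values on a cut, and part~(d) says that it pays for the location of the cut.

\begin{lem}\label{lem:charge}
Let $\sigma$ be a solution and write $\omega_t=\omega_t^\sigma$.
\begin{enumerate}[(a)]\setlength{\itemsep}{0pt}
\item $\Ex_t\,\omega_t(e)\le36\,s(e)\log N$ for every $e\in E$.
\item $\prod_{v\in P}q_t(v;\sigma)\ge2^{-\omega_t(E_P)}$ for every $P\subseteq S(t)$.
\item $\omega_t[v]\ge1/6$ for every $v\in S(t)$.
\item If $Z$ is connected and disjoint from $S(t)$, and $v\in S(t)\cap\partial Z$, then every $e\in E_Z$ satisfies $|t-p(e)|\le6\xi(v)\exp(8\,\omega_t(E_Z))$.
\end{enumerate}
\end{lem}
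\begin{proof}
(a) We have $\Ex_t|t-p(e)|^{-1}\le2\sum_{i=1}^N(i-1/2)^{-1}\le6\log N$. The summand for $\theta$ vanishes unless $e\cap S(t)$ has a vertex of scale~$\theta$. In that case $|t-p(e)|\le6\theta$, which holds for at most $12\theta N$ thresholds. Moreover $e_{>\theta}\subseteq S(t)$ in that case, by Observation~\ref{obs:sweep}(b). So the average of this summand is at most
\[
12\left(1+\log\frac{n_e(e_{>\theta})}{n_e(e_{\ge\theta})}\right).
\]
There are $1+\log N$ scales, and the logarithms telescope to $\log|R_e|\le\log N$. The total over all scales is at most $12(1+2\log N)\le30\log N$.

(b) By concavity of the logarithm and $\xi(v)\le s[v]$,
\[
-\log q_t(v;\sigma)\le\sum_{e\ni v}\frac{s(e)}{\xi(v)}\log\frac{n_e(B_{e,v})}{n_e(B_{e,v}\cup\{v\})}.
\]
Sum over $v\in P$. All terms are non-negative, so for each $e\in E_P$ we may extend the sum to all $v\in e\cap S(t)$. The terms of each scale then telescope, and the total for $e$ is at most $\omega_t(e)$.

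(c) By~\eqref{eq:J}, $|t-p(e)|\le6\xi(v)$ for all $e\ni v$. So $\omega_t[v]\ge s[v]/(6\xi(v))\ge1/6$.

(d) Let $y\in Z$ and $m=\min_{g\ni y}|t-p(g)|$. As $y\notin S(t)$, we have $m>3\xi(y)$. Every $g\ni y$ has $|t-p(g)|\le m+2\xi(y)\le2m$, so $\omega_t[y]\ge\xi(y)/(2m)$. Hence, for all $g,g'\ni y$,
\[
\ln\frac{|t-p(g')|}{|t-p(g)|}\le\frac{2\xi(y)}m\le4\,\omega_t[y].
\]
Choose a hyperedge $f$ that contains $v$ and meets $Z$, and an induced path in $Z$ from $f$ to~$e$. Summing along this path and using~\eqref{eq:path} gives $|t-p(e)|\le|t-p(f)|\exp(8\,\omega_t(E_Z))$. Finally, $|t-p(f)|\le6\xi(v)$.
\end{proof}

Put $L=10^{12}K\log N$, so that $2^{O(L)}=N^{O(K)}$. By Lemmas~\ref{lem:tree} and~\ref{lem:charge}(a), for every solution $\sigma$ and all $a\prec b$,
\begin{equation}\label{eq:decay}
\Ex_t\,\omega_{a,t}^\sigma(\bar F(a,b))\le10^{-9}L\,\lambda^{-3(|b|-|a|)}.
\end{equation}

\subsection{Safe Histories}

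\begin{defn}[history, window, slab, piece]
A \emph{history} at a node $z$ consists of a solution $\sigma$ and, for each $a\prec z$, an open interval called the \emph{window} at~$a$. If $i(a,z)=0$, the window has the form $(-\infty,t)$ or $(t',t)$. If $i(a,z)=1$, it has the form $(t,\infty)$. Here $t'<t$ are thresholds, and in all three cases we write $\tau(a)=t$.

The \emph{cuts} of the history at $a$ are the sets $S_a(t)$ for the finite endpoints $t$ of the window, and $\omega_a$ is the sum of $\omega^\sigma_{a,t}$ over these one or two endpoints. The \emph{slab} at $a$ is the set of vertices $v$ for which $J_a(v)$ lies inside the window. A \emph{piece} is a component of the intersection of all slabs.
\end{defn}

Bounded windows will be needed only for exact counting. Intervals of adjacent vertices intersect, so a neighbour of the slab at $a$ lies in that slab or in a cut at~$a$. Thus every piece is a component of the complement of the union of all cuts of the history. At the root, the pieces are the components of~$H$. A history at a leaf $z$ has no pieces, since a hyperedge meeting a piece would belong to $\bar F(z)$.

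Given a history at $z$, extend $\tau$ by choosing $\tau(c)\in T$ uniformly and independently for all internal nodes $c\succeq z$. This randomness serves only to define an expectation. For $b\succeq z$ and $a\prec b$, put
\[
F(a,b)=\bigcap_{a\prec c\prec b}E_c^{\,i(c,b)}(\tau(c))\ \subseteq\ \bar F(a,b).
\]
For $a\prec z$, let $\ell(a,b)=\omega_a(F(a,b))$. This is the charge from $a$ that survives down to~$b$. For $b=z$ it is not random.

\begin{defn}[potential, safe]
The \emph{potential} of a history at $z$ is
\[
\Psi=\Ex\sum_{b\succeq z}\ \sum_{a\prec c\prec z}\lambda^{2|b|-|c|-|z|}\,\ell(a,b)\,\ell(c,b).
\]
The history is \emph{safe} if $\Psi\le L^2/10$ and $\omega_a(E)\le L/2$ for all $a\prec z$.
\end{defn}

Every history at the root is safe.

\begin{lem}\label{lem:load}
A safe history at $z$ satisfies $\sum_{a\prec z}\ell(a,z)\le L$, and only $O(\log L)$ nodes $a\prec z$ have $\ell(a,z)\ge1/6$.
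\end{lem}
\begin{proof}
The terms of $\Psi$ with $b=z$ give
\[
\sum_{a\prec c\prec z}\lambda^{|z|-|c|}\,\ell(a,z)\,\ell(c,z)\le L^2/10.
\]
Each $\ell(a,z)$ is at most $L/2$. So $\Lambda=\sum_a\ell(a,z)$ satisfies $\Lambda^2\le\Lambda L/2+L^2/5$, which forces $\Lambda\le L$. If $a\prec c$ and both $\ell(a,z)$ and $\ell(c,z)$ are at least $1/6$, then $\lambda^{|z|-|c|}\le4L^2$. So all such nodes except the one nearest the root are within $O(\log L)$ levels of~$z$.
\end{proof}

We next show that a safe history can always be continued. For exact counting it matters that the test for continuing sees only the values on the new cut.

\begin{lem}\label{lem:step}
Fix a safe history with solution $\sigma$ at an internal node~$z$. For every solution $\sigma'$ that agrees with $\sigma$ on the cuts of the history, we can define a set of thresholds that are \emph{good for $\sigma'$}, computable in polynomial time, with the following properties.
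\begin{enumerate}[(a)]\setlength{\itemsep}{0pt}
\item Whether $t$ is good depends on $\sigma'$ only through $\sigma'|_{S_z(t)}$. If $t$ is good, then $\omega_{z,t}^{\sigma'}(E)\le L/4$.
\item At least one threshold is good.
\item Replace $\sigma$ by $\sigma'$ and add a window at $z$ whose finite endpoints are good. The result is a safe history at a child of~$z$.
\end{enumerate}
\end{lem}
\begin{proof}
Replacing $\sigma$ by $\sigma'$ does not change $\omega_a$ for $a\prec z$. Define
\begin{align*}
\Old(t)&=\Ex\Bigl[\,\sum_{b\succ z}\ \sum_{a\prec c\prec z}\lambda^{2|b|-|c|-|z|-1}\,\ell(a,b)\,\ell(c,b)\Bigm|\tau(z)=t\Bigr],\\
\pi(b)&=\Ex\sum_{a\prec z}\omega_a\bigl(F(a,z)\cap F(z,b)\bigr)\qquad\text{for }b\succ z,\\
\New(t)&=\sum_{b\succ z}\lambda^{2(|b|-|z|)}\,\omega_{z,t}^{\sigma'}(\bar F(z,b))\,\pi(b).
\end{align*}
Note that the sets in the definition of $\pi(b)$ do not involve $\tau(z)$. Call $t$ good if
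\[
\Old(t)\le0.0995\,L^2,\qquad\New(t)\le0.0002\,L^2,\qquad\omega_{z,t}^{\sigma'}(E)\le L/4.
\]
Then~(a) holds. To compute the expectations, expand them as sums over one or two hyperedges. By independence, each probability that arises is a product over nodes $c$, and each factor is found by trying all values of $\tau(c)$. This takes polynomial time.

For~(b), first note that $\Ex_t\Old(t)\le\Psi/\lambda\le L^2/10.1$. Next, fix $r\ge1$ and a child $z'$ of~$z$. The sets $F(z,b)$ with $b\succeq z'$ and $|b|=|z|+r$ are pairwise disjoint, by Observation~\ref{obs:sweep}(a) at the node where two such strings diverge. As there are two children, Lemma~\ref{lem:load} shows that $\pi(b)$ sums to at most $2L$ over all $b\succ z$ with $|b|=|z|+r$. By~\eqref{eq:decay},
\[
\Ex_t\New(t)\le\sum_{r\ge1}\lambda^{2r}\cdot10^{-9}L\lambda^{-3r}\cdot2L=2\cdot10^{-7}L^2.
\]
Also $\Ex_t\,\omega_{z,t}^{\sigma'}(E)\le10^{-9}L$, by~\eqref{eq:decay} for a child of~$z$. By Markov's inequality, the three conditions fail on fractions of $T$ of at most $0.996$, $0.001$ and $4\cdot10^{-9}$. These sum to less than~$1$.

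For~(c), consider the potential of the new history. Its terms with $c\prec z$ contribute at most $\Old(\tau(z))$. In the terms with $c=z$, use $F(z,b)\subseteq\bar F(z,b)$ to bound $\ell(z,b)$, and $F(a,b)\subseteq F(a,z)\cap F(z,b)$ to bound $\ell(a,b)$. These terms contribute at most the sum of $\New(t)$ over the finite endpoints $t$ of the window. The new potential is thus at most $(0.0995+0.0004)L^2<L^2/10$. Also $\omega_z(E)\le L/2$.
\end{proof}

\subsection{Listing the Subproblems}

There may be superpolynomially many safe histories. However, they give rise to few subproblems.

\begin{lem}\label{lem:few}
In time $N^{O(K)}$ we can compute a list $\calL$ of subproblems that contains $(C,\sigma|_{\partial C})$ whenever $C$ is a piece of a safe history with solution~$\sigma$.
\end{lem}
\begin{proof}
Let $C$ be a piece of a safe history at~$z$. We describe $C$ by a record of $O(L)$ bits, and then show how to list candidates for $\sigma|_{\partial C}$ from this record.

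\paragraph*{Applying the cuts in reverse order}
List the cuts of the history as $S_j=S_{a_j}(t_j)$ for $j=1,\dots,r$, with the \emph{deepest} nodes first. Choose $u\in C$. Let $Z_0$ be the component of $H$ containing $u$, and let $Z_j$ be the component of $Z_{j-1}\setminus S_j$ containing~$u$. Then $Z_r=C$.

The set $Z_{j-1}$ is connected, contains $u$, and avoids the cuts at every node $c$ with $a_j\prec c\prec z$. So it lies in the slabs at these nodes, and $E_{Z_{j-1}}\subseteq F(a_j,z)$. Put $\ell_j=\omega^\sigma_{a_j,t_j}(E_{Z_{j-1}})$. By Lemma~\ref{lem:load},
\begin{equation}\label{eq:budget}
\sum_j\ell_j\le L.
\end{equation}

Call $j$ \emph{active} if $S_j$ meets $Z_{j-1}$. For active $j$, the set $\partial Z_j\cap Z_{j-1}$ is a non-empty subset of~$S_j$. Let $v_j$ be a vertex of least scale in this set, with respect to the sweep at $a_j$, and let $\theta_j$ be its scale. Put
\[
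P_j=\{v\in S_j\cap Z_{j-1}\mid\xi_{a_j}(v)\ge\theta_j\}.
\]
For inactive $j$, put $P_j=\emptyset$. In both cases $Z_j$ is the component of $Z_{j-1}\setminus P_j$ containing $u$. Hence $\partial Z_j\subseteq P_1\cup\dots\cup P_j$, and the sets $P_j$ are disjoint.

\paragraph*{Describing the piece}
For active $j$, Lemma~\ref{lem:charge}(c) applied to $v_j$ gives $\ell(a_j,z)\ge\ell_j\ge1/6$. Each node has at most two cuts, so by Lemma~\ref{lem:load} only $O(\log L)$ indices are active. Let $e_u$ be the first hyperedge containing $u$, in some fixed order of~$E$. For active $j$, put
\[
o_j=\lfloor t_j/\theta_j\rfloor-\lfloor p_{a_j}(e_u)/\theta_j\rfloor.
\]
Lemma~\ref{lem:charge}(d), applied to $Z_j$ and $v_j$, gives $|o_j|\le1+6\exp(8\ell_j)$.

The record consists of $z$, $u$ and the sequence of triples $(|a_j|,\log(1/\theta_j),o_j)$ for active~$j$. Use a prefix-free code in which an integer $o$ takes $O(\log(2+|o|))$ bits. By~\eqref{eq:budget} and $L\ge\log N$, the length of the record is
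\[
O(\log N)+O(\log L)\cdot O(\log\log N)+O\Bigl(\sum_j\ell_j\Bigr)=O(L).
\]
By Observation~\ref{obs:sweep}(c), the record determines the vertices of $S_j$ of scale at least $\theta_j$, for each active~$j$. It therefore determines the sets $P_j$ and $Z_j$ for these indices in turn, and finally~$C$.

\paragraph*{Describing the values}
Assign values to $P_1$, then to $P_2$, and so on, following the vertex order of the sweep at $a_j$ within~$P_j$. For $v\in P_j$, use the weight $q_{a_j,t_j}(v;\cdot)$. The neighbours of $v$ in $S_j$ that precede it have scale at least $\theta_j$, so the record identifies them. Each of them lies in $P_j$ or in $\partial Z_{j-1}$, so it has already been assigned. Thus the weight can be computed from the record and the earlier values.

By Lemma~\ref{lem:charge}(b), $P_j\subseteq Z_{j-1}$ and~\eqref{eq:budget}, the product of the weights for $\sigma$ is at least $2^{-L}$. Observation~\ref{obs:list} now gives at most $2^L$ assignments to $\bigcup_jP_j\supseteq\partial C$, one of which agrees with~$\sigma$.

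To compute $\calL$, apply this decoding to all $2^{O(L)}$ possible records, skipping those for which it is undefined.
\end{proof}

\section{FPRAS and Exact Counting for bounded Adaptive Width}\label{sec:cq}

Let $(C,\alpha)$ be a subproblem, $z$ an internal node and $t$ a threshold. Call $\beta\colon S_z(t)\cap C\to U$ \emph{cheap} if
\[
\prod_{v\in S_z(t)\cap C}q_{z,t}(v;\alpha\cup\beta)\ge2^{-L}.
\]
The weights are defined because every neighbour of a vertex in $C$ lies in $C\cup\partial C$. By Observation~\ref{obs:list}, the cheap maps can be listed in time $N^{O(K)}$. If $t$ is good for a solution $\sigma'$ with $\sigma'|_{\partial C}=\alpha$, then the restriction of $\sigma'$ to $S_z(t)\cap C$ is cheap, by Lemmas~\ref{lem:charge}(b) and~\ref{lem:step}(a).

\subsection{The proof of Theorem~\ref{thm:fpras}}

Encode the elements of $U$ by distinct strings of $\log N$ bits, and give each vertex its own $\log N$ Boolean variables. The statement that a vertex has a given value is then a conjunction of literals.

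\begin{lem}\label{lem:circuit}
Given $X\subseteq V$, we can compute in time $N^{O(K)}$ a DNNF on the Boolean variables of $X$ whose satisfying assignments are exactly the encodings of the maps $\sigma|_X$, for solutions~$\sigma$.
\end{lem}
\begin{proof}
We define a gate $g(z,C,\alpha)$ for each internal node $z$ and each $(C,\alpha)\in\calL$. For all other arguments, $g(z,C,\alpha)$ denotes the constant false.

The gate is a disjunction over all $t\in T$ and all cheap $\beta\colon S_z(t)\cap C\to U$ such that $\alpha\cup\beta$ satisfies $R_e$ for every $e\in E_C$ inside its domain. The disjunct for $(t,\beta)$ is
\[
\bigwedge_{v\in S_z(t)\cap C\cap X}[v=\beta(v)]\ \wedge\ \bigwedge_{i\in\{0,1\}}\ \bigwedge_{C'}g\bigl(zi,C',(\alpha\cup\beta)|_{\partial C'}\bigr),
\]
where $C'$ ranges over the components of $C\cap V_z^i(t)$. The output is the conjunction, over the components $C$ of $H$, of the gates for $(C,\emptyset)$ at the root. The circuit is built in time $N^{O(K)}$. It is a DNNF because $g(z,C,\alpha)$ involves only the Boolean variables of $C\cap X$.

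Every hyperedge in $E_C$ either lies inside the domain of $\alpha\cup\beta$ or meets exactly one~$C'$. So, by induction from the leaves, an assignment satisfying $g(z,C,\alpha)$ encodes the restriction to $C\cap X$ of an extension of $(C,\alpha)$. Hence the output accepts only restrictions of solutions.

Conversely, let $C$ be a piece of a safe history at $z$ with solution~$\sigma$. We show by induction from the leaves that $g(z,C,\sigma|_{\partial C})$ accepts~$\sigma$. The node $z$ is internal because a piece exists, and the subproblem is in $\calL$ by Lemma~\ref{lem:few}. Choose $t$ good for $\sigma$, and let $\beta=\sigma|_{S_z(t)\cap C}$. Then $(t,\beta)$ gives a disjunct. By Lemma~\ref{lem:step}(c), each $C'$ is a piece of a safe history obtained by adding the window $(-\infty,t)$ or $(t,\infty)$. So this disjunct accepts~$\sigma$. Since all histories at the root are safe, the output accepts every solution.
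\end{proof}

Theorem~\ref{thm:fpras} follows by taking $X$ to be the set of free variables and applying Theorem~\ref{thm:dnnf}.

Taking $X=V$ instead gives a deterministic \emph{search procedure}: in time $N^{O(K)}$ it finds a solution containing a given partial assignment, or reports that there is none.

\subsection{The proof of Theorem~\ref{thm:exact}}

\begin{lem}\label{lem:count}
Let a safe history at $z$ with solution $\sigma$ and a piece $C$ be given, and let $\alpha=\sigma|_{\partial C}$. Then $\ext(C,\alpha)$ can be computed in time $N^{O(K)}$, using calls that solve the same problem for pieces of safe histories at the children of~$z$.
\end{lem}
\begin{proof}
For an extension $\gamma$ of $(C,\alpha)$, let $\sigma_\gamma$ agree with $\gamma$ on $C$ and with $\sigma$ elsewhere. The maps $\sigma_\gamma$ are exactly the solutions that agree with $\sigma$ outside~$C$. They agree with $\sigma$ on the cuts of the history, so Lemma~\ref{lem:step} applies to them.

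An \emph{option} is a pair $(t,\beta)$, with $t\in T$ and $\beta\colon S_z(t)\cap C\to U$, such that $t$ is good for $\sigma_\gamma$ for some extension $\gamma\supseteq\beta$. By Lemma~\ref{lem:step}(a), this then holds for \emph{every} extension containing~$\beta$. We list the options by running through all $t$ and all cheap $\beta$, finding one such $\gamma$ with the search procedure, and testing whether $t$ is good.

By Lemma~\ref{lem:step}(b), each extension contains at least one option. The options that it contains have distinct thresholds. By inclusion--exclusion,
\begin{equation}\label{eq:IE}
\ext(C,\alpha)=\sum_{r\ge1}(-1)^{r+1}\sum_{o_1,\dots,o_r}\#\{\text{extensions containing }\beta_1,\dots,\beta_r\},
\end{equation}
where the inner sum is over options $o_j=(t_j,\beta_j)$ with $t_1<\dots<t_r$.

\paragraph*{Factorising the terms}
Add two dummy options $o_-=(-\infty,\emptyset)$ and $o_+=(\infty,\emptyset)$, and put $S_z(\pm\infty)=\emptyset$. Consider options $o=(t,\beta)$ and $o'=(t',\beta')$ with $t<t'$, not both dummies. If no extension contains both $\beta$ and $\beta'$, put $m(o,o')=0$. Otherwise, find such an extension~$\gamma$. By Lemma~\ref{lem:step}(c), the solution $\sigma_\gamma$ and the window $(t,t')$ give a safe history at a child of~$z$. Its pieces inside $C$ are the components $C'$ of the intersection of $C$ with the new slab. Put
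\[
m(o,o')=\prod_{C'}\ext(C',\sigma_\gamma|_{\partial C'}).
\]
The factors are obtained by the permitted calls. They do not depend on the choice of $\gamma$, because the values on $\partial C'$ are given by $\alpha$, $\beta$ and~$\beta'$.

We claim that the count in~\eqref{eq:IE} equals $\prod_{j=0}^r m(o_j,o_{j+1})$, where $o_0=o_-$ and $o_{r+1}=o_+$. If two consecutive options have no common extension, both numbers are zero. Assume otherwise. Since $J_z(v)$ is an interval, the cuts $S_z(t_j)$ containing a vertex $v$ have consecutive indices. So the maps $\beta_j$ are mutually consistent. The remaining vertices of $C$ are partitioned into the pieces $C'$ for the windows $(t_j,t_{j+1})$. An extension containing all $\beta_j$ restricts to an extension on each of these pieces.

Conversely, choose an extension on each piece and combine these with the~$\beta_j$. Let $e\in E_C$, and choose $j$ with $t_j<p_z(e)<t_{j+1}$. Every vertex of $e$ has $p_z(e)$ in its interval, so it lies in $S_z(t_j)$, in $S_z(t_{j+1})$, or in the slab between them. If $e$ meets a piece $C'$, then $R_e$ is satisfied by the extension chosen there. Otherwise all values on $e$ come from $\alpha$, $\beta_j$ and $\beta_{j+1}$, and $R_e$ is satisfied because $\beta_j$ and $\beta_{j+1}$ have a common extension. This proves the claim.

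\paragraph*{Evaluating the sum}
For the non-dummy options $o$, in order of increasing threshold, compute
\[
f(o)=m(o_-,o)-\sum_{o'}f(o')\,m(o',o),
\]
where $o'$ ranges over the non-dummy options with smaller threshold. By~\eqref{eq:IE} and the claim, $\ext(C,\alpha)=\sum_of(o)\,m(o,o_+)$. There are $N^{O(K)}$ options, and each sequence in~\eqref{eq:IE} has length at most $N$. So all numbers have polynomially many bits, and the time bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Search for a solution, and output $0$ if there is none. Otherwise this solution forms a safe history at the root. The number of solutions is the product of $\ext(C,\emptyset)$ over the components $C$ of $H$. We compute the factors recursively by Lemma~\ref{lem:count}. The recursion ends because histories at leaves have no pieces.

Store the result of each call under the key $(z,C,\sigma|_{\partial C})$, and reuse it whenever the key occurs again. This is correct because the result depends only on the subproblem, whichever history was used to compute it. By Lemma~\ref{lem:few} there are $N^{O(K)}$ keys. So the total time is $N^{O(K)}=N^{O(k\log k)}$.
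\end{proof}

\section{FPTRAS for \#ECQ with bounded Hereditary Adaptive Width}\label{sec:ecq}

We first solve a decision problem, and then use it to implement the oracle of Theorem~\ref{thm:dlm}.

\begin{lem}\label{lem:decide}
Fix $k\ge2$. Given an ECQ $\phi$ with $\saw(\phi)\le k$, a database $\calD$, and a list $U_v\subseteq U$ for each variable $v$, we can decide in time $f(\size{\phi})\cdot\poly(\size{\calD})$, for a computable $f$, whether some solution maps every $v$ into~$U_v$.
\end{lem}
\begin{proof}
Suppose first that there are no disequalities. For a set $Y$ of negated predicates, let $\phi_Y$ consist of the non-negated predicates of $\phi$ and the members of $Y$ with their negations removed. Let $n_Y$ be the number of assignments to all variables of $\phi$ that respect the lists and satisfy~$\phi_Y$. The number of solutions that respect the lists is $\sum_Y(-1)^{|Y|}n_Y$.

To compute $n_Y$, give each atom of $\phi_Y$ its own copy of its relation and delete the tuples that violate the lists. Then apply Theorem~\ref{thm:exact}, which is possible as $\aw(H(\phi_Y))\le k$. Each variable $v$ absent from $\phi_Y$ contributes a further factor~$|U_v|$.

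For the disequalities, encode $U$ by strings of $\log N$ bits, with $N$ as before. Two elements differ exactly when they differ in some bit. For each disequality $y\neq y'$, guess a position and a bit. Restrict $U_y$ to the elements with this bit in this position, and $U_{y'}$ to those with the opposite bit, and then drop the disequality. A solution exists if and only if one exists for some guess. The number of guesses is at most $(2\log N)^{\size{\phi}}$, which is at most a computable function of $\size{\phi}$ times~$N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ecq}]
Let $x_1,\dots,x_r$ be the free variables. If $r=0$, then Lemma~\ref{lem:decide} gives the number of answers. Otherwise, as in~\cite{FGRZ}, consider the $r$-uniform hypergraph on $U\times\{1,\dots,r\}$ with a hyperedge $\{(\alpha(x_i),i)\mid1\le i\le r\}$ for each answer~$\alpha$. Let $W_1,\dots,W_r$ be disjoint vertex sets. Some hyperedge meets all of them if and only if, for some permutation $\rho$, there is a solution respecting the lists $U_{x_i}=\{u\mid(u,i)\in W_{\rho(i)}\}$. So $r!$ applications of Lemma~\ref{lem:decide} implement the oracle of Theorem~\ref{thm:dlm}, and we obtain an FPTRAS. As $\saw(\phi)\le\haw(H(\phi))$, this also proves the ``if'' part of the second statement.

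For the converse, suppose that $\calC$ has unbounded hereditary adaptive width. The class $\calC'$ of all hypergraphs $(\bigcup F,F)$ with $F\subseteq E(H)$ and $H\in\calC$ is recursively enumerable and has unbounded adaptive width. Take a CQ $\phi\in\Phi_{\calC'}$ and a database, whose universe we may assume to be non-empty. By enumerating $\calC$, find $H\in\calC$ from which $H(\phi)$ arises in this way. The time needed depends only on~$\phi$.

For each hyperedge of $H$ that is missing from $H(\phi)$, add a negated predicate on its vertices, with a new relation symbol interpreted by the empty relation. Quantify the new variables existentially. The resulting query lies in $\Phi_\calC$ and has the same answers as~$\phi$. An FPTRAS for $\ECQ(\Phi_\calC)$ would therefore decide, with bounded error and in fixed-parameter time, whether $\phi$ has an answer. By Theorem~\ref{thm:hard}, this contradicts the intractability of $\Wone$.
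\end{proof}

\section{Extensions}

Theorem~\ref{thm:fpras} extends to unions of CQs of bounded adaptive width with the same free variables, since a disjunction of the circuits from Lemma~\ref{lem:circuit} is again a DNNF.

DNNFs are closed under fixing variables. So the same circuits allow the answers to be listed with polynomial delay, by backtracking over the Boolean variables. They also allow the answers to be sampled almost uniformly in polynomial time, by the reduction of Jerrum, Valiant and Vazirani~\cite{JVV} from sampling to approximate counting.

We have made no attempt to optimise the constants, and we do not know whether the exponent $O(k\log k)$ can be reduced to $O(k)$.

\end{document}
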